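\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Fo}{F_\bullet}
\newcommand{\Eo}{E_\bullet}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\WW}{\mathbb W}
\newcommand{\KK}{\mathbb K}
\newcommand{\NN}{\mathcal N}
\newcommand{\btau}{\boldsymbol\tau}
\newcommand{\bkappa}{\tilde{\boldsymbol\kappa}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{cInd}
\DeclareMathOperator{\Hom}{Hom}
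\DeclareMathOperator{\Jord}{Jord}

\title{Enhanced Langlands parameters of supercuspidal representations\\ for classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a symplectic, orthogonal or unitary group over a $p$-adic field, with $p$ odd. For every supercuspidal representation $\pi$ of $G$ we determine, from its inducing type, the character of the component group that labels $\pi$ inside its L-packet, together with the packet itself. The type gives a depth zero representation of the centralizer of a semisimple element $\beta$. We show that the two representations carry the same labels, apart from one explicit sign, once the Hermitian forms of the centralizer are rescaled by derivatives of the characteristic polynomial of $\beta$. No tameness, regularity or genericity is assumed. The proof is an exact reduction of standard intertwining operators to depth zero, combined with the local intertwining relation. As an application we obtain the labels of epipelagic representations, including the wildly ramified ones.
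\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The local Langlands correspondence (LLC) for a $p$-adic classical group $G$ attaches to an irreducible representation $\pi$ a pair $(\varphi_\pi,\xi_\pi)$, called its enhanced parameter. The Langlands parameter $\varphi_\pi$, or equivalently the endoscopic lift of $\pi$ to a general linear group, names the L-packet of $\pi$. The character $\xi_\pi$ of the component group names $\pi$ inside the packet. It is $\xi_\pi$ that enters Arthur's multiplicity formula, the Gan--Gross--Prasad conjecture and the description of the theta correspondence. The correspondence is obtained by global methods \cite{Ar,Mok,KMSW}, which give no recipe for either datum.

When $p$ is odd, Stevens \cite{St08} has constructed all supercuspidal representations of $G$ by compact induction, and one wants to read off $(\varphi_\pi,\xi_\pi)$ from the inducing type. Tam \cite{Tam} computes $\varphi_\pi$ for epipelagic representations and lists the members of their packets. He leaves arbitrary supercuspidal representations open, and does not attach characters to the members of a packet.

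In this paper we determine the whole pair, for all supercuspidal representations and all odd $p$. The main point is $\xi_\pi$. The supercuspidal case is the essential one, since the enhanced parameters of the other irreducible representations are obtained from it through Jacquet modules and the Langlands classification \cite{Moe,Xu}.

\subsubsection*{The methodology}

Let $G=\UU(V,h)$ be the isometry group of a Hermitian space of dimension $N$ over $F$, normalized as in Section \ref{spaces}. A cuspidal type is built on a semisimple element $\beta=\sum_{i\in I}\beta_i$ of the Lie algebra of $G$. We have $V=\perp_{i\in I}V_i$, where $V_i$ has dimension $n_i$ over the field $E_i=F[\beta_i]$. We always include an index $o$ with $\beta_o=0$, allowing $V_o=0$. The centralizer $G_\beta$ is the product of the isometry groups of the $E_i$-spaces $V_i$. They are unitary groups, except that the factor of index $o$ has the same type as $G$.

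Write $\pi=\cInd_J^G(\kappa\otimes\tau)$, where $\kappa$ is the extension of a Heisenberg representation normalized in Lemma \ref{kappa}. Then $\tau$ also induces a depth zero supercuspidal representation $\bigotimes_i\pi_i$ of $G_\beta$. In the same way each depth zero supercuspidal representation $\varrho$ of $\GL_m(E_i)$ gives a supercuspidal representation $\mathcal L_i(\varrho)$ of $\GL_{m[E_i:F]}(F)$, whose type is written down in (\ref{lift}).

The labels of $\pi_i$ depend on the Hermitian form of $V_i$ and not only on its isometry group, so we must say which form is meant. Let $\Phi$ be the characteristic polynomial of $\beta$, and put
\begin{equation}\label{Delta}
\Delta_i'=\frac{\Phi(x)}{(x-\beta_i)^{n_i}}\Big|_{x=\beta_i},\qquad
\Delta_i=\begin{cases}\Delta_i'/\beta_i&\text{if $G$ is even orthogonal and $i\ne o$,}\\ \Delta_i'&\text{otherwise.}\end{cases}
\end{equation}
We equip $V_i$ with the $E_i$-form $h_i$ defined by
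\begin{equation}\label{hi}
h|_{V_i}=\tr_{E_i/F}(\Delta_i^{-1}h_i).
\end{equation}
Let $e(V_i)=\pm1$ be the sign of this space as a pure inner form. In the unitary case it is $\sgn_{E_i}(\det h_i)$, where $\sgn_{E_i}$ is the quadratic character attached to $E_i$ over the fixed field of its involution.

Earlier computations of $\varphi_\pi$ from types use reducibility points. These are constant on L-packets, so they cannot detect $\xi_\pi$. We use instead the local intertwining relation, which expresses $\xi_\pi$ through the phase of the residue of a standard intertwining operator. We therefore compute the operator itself.

\subsubsection*{The main results}

For a supercuspidal $\pi$ write $\varphi_\pi=\bigoplus_{(\rho,a)\in\Jord(\pi)}\rho\boxtimes S_a$, where $S_a$ is the $a$-dimensional irreducible representation of $\mathrm{SL}_2(\mathbb C)$. We view $\xi_\pi$ as a function $\Jord(\pi)\to\{\pm1\}$. The Whittaker data are fixed in Section \ref{spaces}.

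\begin{thm}\label{main}
Let $p$ be odd, and let $\pi$ be a supercuspidal representation of a symplectic, orthogonal or unitary group $G$. Let $\pi_i$ be the associated depth zero representations of the groups $\UU(V_i,h_i)$.
\begin{enumerate}[(i)]
\item The maps $(\varrho,a)\mapsto(\mathcal L_i(\varrho),a)$ form a bijection $\bigsqcup_{i\in I}\Jord(\pi_i)\to\Jord(\pi)$.
\item For $(\varrho,a)\in\Jord(\pi_i)$, with $\varrho$ a representation of $\GL_m(E_i)$, we have
$$\xi_\pi(\mathcal L_i(\varrho),a)=u_i^{am}\,\xi_{\pi_i}(\varrho,a).$$
Here $u_i=1$, unless $i=o$ and $G$ is symplectic or even orthogonal. For $G$ symplectic, $u_o=\prod_{j\ne o}e(V_j)$. For $G$ even orthogonal, $u_o$ is the sign (\ref{uo}), which does not affect the restriction of $\xi_\pi$ to the component group for $\mathrm{SO}(V)$.
\end{enumerate}
\end{thm}

In depth zero, $\xi_\pi$ is given by a sum over two finite classical groups and by tame root numbers (Proposition \ref{depthzero}). The theorem therefore turns the determination of every supercuspidal enhanced parameter into a finite computation. When $n_i=1$ the answer is a closed formula.

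\begin{cor}\label{epi}
Suppose that $i\neq o$ and $V_i=E_i$, with $h(x,y)=\tr_{E_i/F}(c_ix\bar y)$ on $V_i$. Then $i$ contributes a single block $(\rho_i,1)$ to $\Jord(\pi)$, and
$$\xi_\pi(\rho_i,1)=\sgn_{E_i}\bigl(c_i\,\Phi'(\beta_i)\bigr),$$
where $\Phi'(\beta_i)$ is replaced by $\Phi'(\beta_i)/\beta_i$ if $G$ is even orthogonal. This applies to every positive depth block of every epipelagic representation in \cite{Tam}, also when $p$ divides $[E_i:F]$.
\end{cor}

We use the LLC and the local intertwining relation as stated in Section \ref{classical}. Our results carry the same hypotheses as these, for which see \cite{AGIKMS}. We describe $\varphi_\pi$ through representations of general linear groups, and do not try to make the LLC for $\GL_n$ more explicit.

\subsubsection*{Further details}

The proof has three steps. In Section \ref{types} we normalize the extensions $\kappa$ at all vertices simultaneously, by comparing them with one Weil representation of $G_\beta$, attached to the $p$-adic symplectic space $\mathfrak g/\mathfrak g_\beta$. In Section \ref{red} we follow the intertwining integral along a line in the building, one wall at a time. It equals the corresponding integral for the centralizer times a single factor, which is the same at every wall (Proposition \ref{reduction}). This gives part (i).

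In Section \ref{calc} we evaluate that factor, which is essentially a Weil index. This is where $\Delta_i$ appears. The calculation shows that the quotient of the two labels in part (ii) does not depend on $\pi$. We then find the quotient from one representation whose label is forced by the product formula for $\xi_\pi$. In this way we never need a wild root number or a Whittaker function of a wild representation.

\subsubsection*{Related literatures}

For symplectic groups, Blondel, Henniart and Stevens \cite{BHS} determine $\varphi_\pi$ up to an unramified twist in each block, building on \cite{Bl,MS} and on the depth zero case \cite{LS}. The twist was resolved for special families in \cite{BT,BHS2,Tam}. Part (i) of the theorem resolves it in general, which we need in order to state part (ii). Kurinczuk, Skodlerack and Stevens \cite{KSS} conjecture that the Hermitian spaces $V_i$ reflect the restriction of the enhanced parameter to wild inertia.

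For tamely ramified groups, Kaletha \cite{Ka} constructs explicit packets of non-singular supercuspidal representations. Oi \cite{Oi} compares toral packets with Arthur's, and Cotner and Feng \cite{CF} compare Kaletha's parameters with those of Fargues and Scholze. We know of no earlier determination of Arthur's labels that covers both singular and wildly ramified supercuspidal representations.

Several ideas used below come from elsewhere. The Weil representation was applied to beta-extensions by Blondel \cite{Bl}. Its role in normalizing tame types appears in \cite{FKS,FK}, and tame Hecke algebras are reduced to depth zero in \cite{AFMO}. Moving a type along a line in the building goes back to Dat \cite{Da} and Kim--Yu \cite{KY}. Residues of intertwining operators were related to endoscopy by Goldberg and Shahidi \cite{GS}. The shape of (\ref{hi}) is suggested by the role of Kostant sections in \cite{DR}, and by Waldspurger's formulas for transfer factors \cite{Wa}.

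\subsection{Notations and conventions}

Let $\Fo$ be a finite extension of $\mathbb Q_p$, with $p$ odd, and let $F/\Fo$ have degree at most $2$, with conjugation $z\mapsto\bar z$. Fix a conjugation invariant character $\psi$ of $F$ with conductor $\mathfrak p_F$. For a finite extension $E/F$ we use $\psi_E=\psi\circ\tr_{E/F}$, and over the fixed field $\Eo$ of an involution of $E$ we use the restriction of $\psi_E$. Section \ref{classical} holds for any conductor. Sesquilinear forms are linear in the first variable, and $\det h$ is a Gram determinant.

We identify a supercuspidal representation $\rho$ of a general linear group with its parameter, and write $\omega_\rho$ for its central character. Self-dual always means conjugate self-dual. We write $\varepsilon(\cdot)$ for the root number at $1/2$, and $A\doteq B$ if $A$ is a positive real multiple of $B$. We let $[N]\in\{0,1\}$ be the residue of $N$ modulo $2$.

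The Weil index $\gamma(Q)$ of a quadratic form is the phase of $\int\psi(Q(x))\,dx$ over a large lattice. If $E\ne\Eo$, put $\lambda_E=\varepsilon(\sgn_E)$. Then $\lambda_E^2=\sgn_E(-1)$, and a Hermitian form $Q$ of rank $k$ over $E$ has Weil index
\begin{equation}\label{herm}
\gamma(Q)=\lambda_E^k\sgn_E(\det Q).
\end{equation}

\section{Classical groups}\label{classical}

\subsection{Normalized Hermitian spaces}\label{spaces}

Let $(V,h)$ be a non-degenerate $\epsilon_h$-Hermitian space of dimension $N$ over $F$, and let $G$ be its full isometry group. We exclude the split orthogonal plane. By rescaling $h$ we arrange that $\epsilon_h=(-1)^{N-1}$ unless $G$ is even orthogonal, and that $\det h=1$ if $G$ is odd orthogonal. In all cases $\det h\in\Fo$.

Let $\KK_N$ be the space $F[x]/(x^N)$ with the form $(x^j,x^k)\mapsto(-1)^k\delta_{j+k,N-1}$, which has determinant $1$. Put $e(V)=1$ if $V\cong\KK_N$, or if $G$ is even orthogonal and $V\supset\KK_{N-1}$. Otherwise put $e(V)=-1$. On the space with $e(V)=1$ we use the Whittaker datum $u\mapsto\psi(\tr(xu))$. Here $u$ is unipotent and stabilizes the flag $\langle1\rangle\subset\langle1,x\rangle\subset\cdots$, and in the even orthogonal case $x$ acts by zero on $\KK_{N-1}^\perp$.

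Since $\overline{\Delta_i'}=(-1)^{N-n_i}\Delta_i'$, the spaces $(V_i,h_i)$ of (\ref{hi}) are again normalized. For the determinant in the orthogonal case, note that $\det(h|_{V_o^\perp})\equiv\Delta_o$ modulo squares, because $h(\beta\cdot,\cdot)$ is alternating.

\begin{lem}\label{kostant}
Let $\Phi$ be the characteristic polynomial of an element $\beta$ as in the Introduction. Then $\perp_i\tr_{E_i/F}(\Delta_i'^{-1}\KK_{n_i})\cong\KK_N$. If $F=\Fo$ and $n_o=0$, then $\perp_i\tr_{E_i/F}(\beta_i\Delta_i'^{-1}\KK_{n_i})$ contains $\KK_{N-1}$.
\end{lem}
\proof
On $F[x]/(\Phi)$ consider the form given by the sum of the residues of $f(x)\bar g(-x)\,dx/\Phi(x)$ at the roots of $\Phi$. In the basis $x^k$ its Gram matrix is anti-triangular, with the same anti-diagonal as $\KK_N$. So the space is isometric to $\KK_N$. The summand belonging to $\beta_i$ is $E_i[u]/(u^{n_i})$, with $u=x-\beta_i$. In the basis $u^k$ it is anti-triangular, with the anti-diagonal of $\Delta_i'^{-1}\KK_{n_i}$. This proves the first claim. For the second, multiply the differential by $x$ and restrict to the span of $1,\dots,x^{N-2}$.
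\hfill$\blacksquare$

\subsection{The local Langlands correspondence}

We use the LLC of \cite{Ar,Mok} with its extensions to pure inner forms and to full even orthogonal groups \cite{KMSW,Is2,MR,AG,CZ1,CZ2}. A representation of an odd orthogonal group has the enhanced parameter of its restriction to $\mathrm{SO}(V)$. The dimension $\hat N$ of $\varphi_\pi$ is $N+1$ for $G$ symplectic, $N-1$ for $G$ odd orthogonal, and $N$ otherwise.

Let $X$ be an $F$-space of dimension $n$. Put $W=X\oplus V\oplus X^\vee$, with $X\oplus X^\vee$ hyperbolic, and $\mathcal G=\UU(W)$. Let $P=MU$ be the stabilizer of $X$, with $M=\GL(X)\times G$ and opposite $\bar P=M\bar U$. For a supercuspidal $\sigma=\rho\otimes\pi$ put $\sigma_s=\rho|\det|^s\otimes\pi$, and let $I(s)$ be the normalized induction of $\sigma_s$ from $P$. The integral
$$\ell_s(f)=\int_{\bar U}f(\bar u)\,d\bar u,\qquad f\in I(s),$$
converges for $\Re(s)\gg0$ and continues rationally. It defines the standard operator $(J_{\bar P|P}f)(g)=\ell_s(g\cdot f)$, and $J_{P|\bar P}J_{\bar P|P}$ is a scalar $j(s,\sigma)$. We need the following facts about a supercuspidal $\pi$.

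\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} The product of the values of $\xi_\pi$ is $e(V)$. For unitary groups, twisting $\pi$ by a character of the determinant twists $\varphi_\pi$ accordingly and preserves $\xi_\pi$.
\item\label{L2} If $(\rho,a)\in\Jord(\pi)$ and $a>2$, then $(\rho,a-2)\in\Jord(\pi)$ and $\xi_\pi(\rho,a)=-\xi_\pi(\rho,a-2)$. Also $\xi_\pi(\rho,2)=-1$. A discrete parameter that is trivial on $\mathrm{SL}_2(\mathbb C)$ has a supercuspidal packet \cite{Moe,MR,Xu}.
\item\label{L3} For $\rho$ self-dual and an integer $a\ge1$, the function $j(s,\rho\otimes\pi)$ vanishes at $s=(a+1)/2$ if and only if $a$ is the largest integer with $(\rho,a)\in\Jord(\pi)$. This follows from \ref{L2} and the expression of the Plancherel measure by gamma factors.
\item\label{L4} If $\pi$ has depth zero, so does every $\rho$ in $\Jord(\pi)$ \cite{LS}.
\item\label{L5} We have $\omega_\pi(-1)=\varepsilon(\varphi_\pi)/\varepsilon(\det\varphi_\pi)$ for $G$ symplectic or even orthogonal. For $G$ unitary, $\omega_\pi(-1)=\det\varphi_\pi(\zeta)$, where $\bar\zeta=-\zeta\neq0$. See \cite{LR} and \cite[Sec 10]{GGP}.
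\end{enumerate}

\subsection{The local intertwining relation}

For a non-degenerate sesquilinear form $b$ on $X$, let $w_b\in\mathcal G$ be the element that is trivial on $V$, exchanges $X$ and $X^\vee$, and satisfies $h(x,w_bx')=b(x,x')$. If $b$ is $(-\epsilon_h)$-Hermitian, then $w_b^2=-1$ on $X\oplus X^\vee$.

Identify $X$ with $\KK_n$ and let $b_0$ be its form. Arthur's representative of the non-trivial Weyl element for $M$ is
$$\dot w=w_{tb_0}\cdot(-1_V)^n.$$
Here $t=(-1)^n$ for $G$ symplectic or unitary. For $G$ orthogonal, the square class of $t\in F^\times$ depends only on $n$ and the parity of $N$, and $t=-2$ if $n=1$ and $N$ is even. This is computed from the Tits representative $x^j\mapsto(-1)^{k-1-j}x^{k-1-j}$ of the longest element of $\GL(\KK_k)$, using $(W,(-1)^nh)\cong\KK_{N+2n}$ for $V=\KK_N$. In the orthogonal case the pinning contributes a power of $2$.

For self-dual $\rho$, let $\mathcal A_\rho$ be the Whittaker normalized isomorphism from the $\dot w$-conjugate of $\rho$ to $\rho$. It does not depend on $V$, and it is unchanged when $\rho$ is twisted by a self-dual character.

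Suppose that $(\rho,1)\in\Jord(\pi)$. The local intertwining relation says that the operator sending $f$ to
\begin{equation}\label{LIR}
g\longmapsto e(V)^n\,\lambda(\dot w)^{-1}\prod_{k=1,2}\frac{\varepsilon(ks,r_k)L(1+ks,r_k)}{L(ks,r_k)}\;\mathcal A_\rho\int_Uf(\dot w^{-1}ug)\,du
\end{equation}
is, at $s=0$, a positive multiple of the scalar $\xi_\pi(\rho,1)$. Here $r_1=\rho\otimes\varphi_\pi^\vee$, taken with the additive character $\psi\circ\tr_{F/\Fo}$, and $r_2=R\circ\rho$. The representation $R$ and the constant $\lambda(\dot w)$ are given in the table, whose last column is used below and where $\zeta\in F$ is as in \ref{L5}.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|}\hline
$G$&$R$&$\lambda(\dot w)$&$k(V,\rho)$\\\hline
unitary&$\mathrm{As}^{(-1)^N}$&$\lambda_F^{n(n-1)/2+n[N]}$&$e(V)^n\lambda(\dot w)^{-1}\omega_\rho(\zeta)^N$\\
symplectic&$\wedge^2$&$1$&$\varepsilon(\rho)\,\omega_\rho(-1)^{N/2}$\\
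odd orthogonal&$\mathrm{Sym}^2$&$1$&$1$\\
even orthogonal&$\wedge^2$&$\varepsilon(\det\varphi_\pi)^n$&$e(V)^n\omega_\rho(\det h)$\\\hline
\end{tabular}
\end{center}
The relation is proved in \cite{Ar,Mok,AGIKMS,KMSW,Is2}. For this explicit form see \cite[Sec 7]{GI}, \cite[Sec 3.7]{AG}, \cite[Sec 7]{Is1} and \cite{At,CZ1,CZ2}. In the even orthogonal case the factor $e(V)^n$ only fixes a convention for distinguishing $\pi$ from $\pi\otimes\det$.

\begin{prop}\label{residue}
Let $(\rho,1)\in\Jord(\pi)$. For $w\in N_{\mathcal G}(M)\smallsetminus M$ there is an invertible operator $\mathsf r_\pi(w)$ such that $\Res_{s=0}\ell_s(f)=\mathsf r_\pi(w)f(w)$ for all $f$. We have $\mathsf r_\pi(w_{zb})\doteq\omega_\rho(z)\mathsf r_\pi(w_b)$ for $z\in F^\times$, and
\begin{equation}\label{LIR2}
\xi_\pi(\rho,1)\doteq k(V,\rho)\,\varepsilon(R\circ\rho)\,\mathcal A_\rho\,\mathsf r_\pi(w_{tb_0}).
\end{equation}
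\end{prop}
\proof
The factor $L(s,r_1)$ has a simple pole at $0$ with positive residue. The other L-values in (\ref{LIR}) are positive, since the $r_k$ are tempered and self-dual and $L(s,r_2)$ is regular at $0$. The integral in (\ref{LIR}) at $g=1$ is $\ell_s(\dot w^{-1}\cdot f)$. So $\mathsf r_\pi(\dot w)$ exists, and
$$\xi_\pi(\rho,1)\doteq e(V)^n\lambda(\dot w)^{-1}\varepsilon(r_1)\varepsilon(r_2)\,\omega_\pi(-1)^n\mathcal A_\rho\,\mathsf r_\pi(w_{tb_0}).$$
The operators for other $w$ come from the left $M$-equivariance of $f$, and $w_{zb}w_b^{-1}$ acts on $X$ by $z^{-1}$.

It remains to evaluate $\varepsilon(r_1)$. In the unitary case $r_1$ is conjugate orthogonal, so $\varepsilon(r_1)=\det r_1(\zeta)$ by \cite[Sec 5]{GGP}. In the odd orthogonal case $n$ is even and $r_1$ is a tensor product of symplectic representations, so $\varepsilon(r_1)=1$ \cite[Sec 9]{GP}. For orthogonal representations $A$ and $B$, Deligne's theorem \cite{De}, applied to $(A-\dim A)\otimes(B-\dim B)$, gives
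\begin{equation}\label{deligne}
\varepsilon(A\otimes B)=\varepsilon(A)^{\dim B}\varepsilon(B)^{\dim A}(\det A,\det B),
\end{equation}
where the last factor is a Hilbert symbol. Also $\varepsilon(A)^2=\det A(-1)$, and $\det\varphi_\pi$ corresponds to $(-1)^{N/2}\det h$ in the even orthogonal case. Together with \ref{L5}, these facts give the last column of the table.
\hfill$\blacksquare$

\section{Cuspidal types}\label{types}

\subsection{Semisimple strata}

Let $[\Lambda,-,0,\beta]$ be a skew semisimple stratum in $V$, and $\theta$ a skew semisimple character for it. We view $\Lambda$ as a self-dual lattice function with rational jumps, with $\varpi_F\Lambda(r)=\Lambda(r+1)$. Let $\mathfrak g$ be the Lie algebra of $G$. The space $\WW=\mathfrak g/\mathfrak g_\beta$ carries the symplectic $\Fo$-form $\langle x,y\rangle=\tr(\beta[x,y])$. We use the following results of \cite{BK,St05,St08,MS,KSS}.

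\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} The character $\theta$ lives on $H^1=(1+\mathfrak H^1)\cap G$, which is contained in $J^1=(1+\mathfrak J^1)\cap G$. The group $J=G_{\beta,\Lambda}J^1$ normalizes $H^1$, $J^1$ and $\theta$, and $\mathsf G=J/J^1$ is the reductive quotient of the stabilizer $G_{\beta,\Lambda}$. The images $L$ and $L^\perp$ of $\mathfrak J^1\cap\mathfrak g$ and $\mathfrak H^1\cap\mathfrak g$ in $\WW$ are dual for $\psi\langle\,,\rangle$; this is the exact sequence of \cite[Lem 3.17]{St05}. We have $J^1/H^1\cong L/L^\perp$, and $\theta$ of a commutator is given by $\psi\langle\,,\rangle$. So there is a unique irreducible representation $\eta$ of $J^1$ containing $\theta$, and $\dim\eta$ is a power of $p$.

\item\label{S2} Call $\Lambda$ a \textbf{vertex} if its jumps on each $V_i$ lie in $(2e_{E_i/F})^{-1}\mathbb Z$. Then $\mathsf G$ is a product of finite isometry groups, two for each $i$, and $\eta$ extends to $J$ \cite[Th 4.1]{St08}. Call an irreducible representation $\tau$ of $\mathsf G$ \textbf{cuspidal} if the unipotent radical of the stabilizer of a non-zero isotropic subspace never fixes a non-zero vector. For such $\tau$ and any extension $\kappa$ of $\eta$, the representation $\cInd_J^G(\kappa\otimes\tau)$ is irreducible supercuspidal and contains $\kappa\otimes\tau$ once. Every supercuspidal representation arises so \cite[Th 7.14]{St08}, \cite{MS}. The case of $\mathrm O(V)$ follows from that of $\mathrm{SO}(V)$ by Clifford theory.

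\item\label{S3} The character $\theta$ transfers to any $\epsilon_h$-Hermitian space with a skew action of $\prod_{i\in I}E_i$ and any self-dual lattice function over its ring of integers. Some components may be zero, and a null component may be added if $V_o=0$. The simple components $\theta_i$ of $\theta$, viewed as simple characters of general linear groups, have distinct endo-classes, and only $\theta_o$ has depth zero. See \cite[Sec 9]{KSS} and \cite{BHS}.

\item\label{S4} Let $V=X'\oplus V'\oplus X'^\vee$ be a $\beta$-stable decomposition that splits $\Lambda$, with Levi subgroup $M'$ and unipotent radicals $U',\bar U'$. Then $H^1$ and $J^1$ have Iwahori decompositions, and $\theta$ is trivial on $H^1\cap U'$ and $H^1\cap\bar U'$. On $V'$ the character $\theta$ restricts to its transfer. If $X'\subset V_i$, it restricts on $\GL(X')$ to the square of the transfer of $\theta_i$ \cite[Sec 5]{St08}.
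\end{enumerate}

In the situation of \ref{S4} we have $\WW=\WW_{M'}\perp(\WW_+\oplus\WW_-)$, where $\WW_\pm$ are the images of the Lie algebras of $U'$ and $\bar U'$. The lattices $L$ and $L^\perp$ decompose accordingly. Modulo $\ker\theta$, the groups $J^1\cap U'$ and $J^1\cap\bar U'$ commute with $J^1\cap M'$. Hence
\begin{equation}\label{factor}
\eta\cong\eta_{M'}\otimes S.
\end{equation}
Here $\eta_{M'}$ is the Heisenberg representation of $J^1\cap M'$, and $S$ is that of $L_+/L_+^\perp\oplus L_-/L_-^\perp$, where $L_\pm=L\cap\WW_\pm$ and $L^\perp_\pm=L^\perp\cap\WW_\pm$.

\subsection{Weil representations}

Let $\WW$ be any symplectic $\Fo$-space, and $T$ an invertible semisimple element of its Lie algebra. In our applications $T=\operatorname{ad}\beta$. The algebra $\Fo[T]$ is a product of fields $K_f$, indexed by irreducible polynomials $f$, and it has the involution $T\mapsto-T$. For every even irreducible $f$ we fix, once and for all, a character $\chi_f$ of $K_f^\times$ of order dividing $4$ that extends $\sgn_{K_f}$. If $m$ commutes with $T$ and preserves a $T$-stable subspace $\mathbb Y=\bigoplus_f\mathbb Y_f$, we put
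$$\chi(m|\mathbb Y)=\prod_{f\text{ even}}\chi_f\bigl({\det}_{K_f}(m|\mathbb Y_f)\bigr).$$

Let $\mathsf h$ be the Heisenberg representation with $\mathsf h(x)\mathsf h(y)=\psi(\frac12\langle x,y\rangle)\mathsf h(x+y)$. The centralizer of $T$ in $\mathrm{Sp}(\WW)$ is a product of unitary and general linear groups. By \cite{Ku,HKS}, the $\chi_f$ determine a Weil representation $\omega$ of this centralizer, with two properties. First, $\omega$ takes $T$-stable orthogonal sums to tensor products. Second, let $\WW=\WW_+\oplus\WW_-$ be a $T$-stable polarization. If $m$ preserves both summands, then in the Schr\"odinger model on functions on $\WW_-$,
\begin{equation}\label{levi}
(\omega(m)\phi)(x)=\chi(m|\WW_+)\,|\det(m|\WW_+)|^{1/2}\phi(m^{-1}x).
\end{equation}
Note that $\chi(m|\WW_+)=\chi(m|\WW_-)$. If $w$ commutes with $T$ and exchanges $\WW_+$ and $\WW_-$, we define a number $c(w)$ of modulus $1$ and a Haar measure $d_w$ on $\WW_-$ by
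$$(\omega(w)\phi)(0)=c(w)\int_{\WW_-}\phi\,d_w.$$

For a lattice $L\supset L^\perp$, the space $\omega^{L^\perp}$ of $L^\perp$-fixed vectors is the Heisenberg representation of $L/L^\perp$. If $L=L_+\oplus L_-$, it consists of the functions on $\mathsf W=L_-/L_-^\perp$. Let $e_+$ and $e_-$ be the unit vectors that are positive multiples of the characteristic functions of $L_-^\perp$ and $L_-$. Then $e_\pm$ spans the $L_\pm$-fixed vectors, and $(e_+,e_-)=|\mathsf W|^{-1/2}$.

\begin{lem}\label{weil}
\begin{enumerate}[(i)]
\item We have $c(mw)\,d_{mw}=\chi(m|\WW_+)|\det(m|\WW_+)|^{1/2}c(w)\,d_w$.
\item If $w$ preserves $L$, then $\omega(w)e_\pm=c(w)e_\mp$, and $L_-^\perp$ has $d_w$-volume $|\mathsf W|^{-1/2}$. In particular $c(w)^2=\chi(w^2|\WW_+)$.
\item If $w^2=-1$, then $c(w)^{-1}$ is the Weil index of the form $x\mapsto\frac12\langle x,wx\rangle$ on $\WW_+$.
\end{enumerate}
\end{lem}
\proof
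Part (i) follows from (\ref{levi}). In (ii), unitarity gives $\omega(w)e_\pm=c_\pm e_\mp$ with $|c_\pm|=1$. Evaluating the equation for $e_+$ at $0$ gives $c_+=c(w)$ and the volume. Then $(\omega(w)e_+,e_+)=(e_+,\omega(w)^{-1}e_+)$ gives $c_+=c_-$.

For (iii), let $\delta_+$ be the Dirac distribution at $0$ and $\delta_-$ the constant function $1$. They are fixed by $\mathsf h(\WW_+)$ and $\mathsf h(\WW_-)$ respectively. Let $\bar u$ fix $\WW_-$ and send $x\in\WW_+$ to $x+wx$, and define $u$ in the same way with the signs exchanged. These elements are symplectic and commute with $T$, and $w=u\bar uu$. The splitting over unipotent radicals is unique, so $\omega(u)\delta_+=\delta_+$ and $\omega(\bar u)\delta_-=\delta_-$. Hence $c(w)\doteq(\omega(\bar u)\delta_+,\delta_+)$. Now $\delta_+\doteq\int_{\WW_+}\mathsf h(x)\delta_-\,dx$, so
$$\omega(\bar u)\delta_+\doteq\int_{\WW_+}\mathsf h(x+wx)\delta_-\,dx=\int_{\WW_+}\psi\bigl(-\tfrac12\langle x,wx\rangle\bigr)\mathsf h(x)\delta_-\,dx.$$
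Evaluating at $0$ gives the result.
\hfill$\blacksquare$

\subsection{Normalized extensions}

The group $G_\beta$ acts on $\WW=\mathfrak g/\mathfrak g_\beta$ and commutes with $T=\operatorname{ad}\beta$. So $G_{\beta,\Lambda}$ acts on $\omega^{L^\perp}$, which has the same dimension as $\eta$. For two characters we write $\alpha\sim\alpha'$ if $\alpha/\alpha'$ has order a power of $p$.

\begin{lem}\label{kappa}
If $\Lambda$ is a vertex, then $\eta$ has a unique extension $\kappa$ to $J$ with the following properties.
\begin{enumerate}[(a)]
\item $\det\kappa\sim\det\omega^{L^\perp}$ on $G_{\beta,\Lambda}$.
\item For every decomposition as in \ref{S4} in which $X'$ reduces into a single factor of $\mathsf G$, the group $J\cap U'$ acts trivially on the $(J^1\cap U')$-fixed vectors.
\end{enumerate}
\end{lem}
\proof
Any two extensions differ by a character of $\mathsf G$. As $\dim\eta$ is a power of $p$, a unique twist of order prime to $p$ achieves (a).

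By (\ref{factor}), $J^1\cap M'$ acts irreducibly on the $(J^1\cap U')$-fixed vectors, and $J\cap U'$ commutes with this action. So $J\cap U'$ acts through a character of its image $\mathsf U'$ in $\mathsf G$, and this character is invariant under $\GL(\mathsf X')$, where $\mathsf X'$ is the reduction of $X'$. The group $\mathsf U'$ is an extension of $\Hom(\mathsf V',\mathsf X')$ by a space of forms. An invariant character is trivial on the forms, unless the factor is symplectic over $\mathbb F_3$ and $\dim\mathsf X'=1$. In that case the forms are commutators if $\mathsf V'\ne0$. The element $-1$ shows that $\Hom(\mathsf V',\mathsf X')$ has no non-trivial invariant character.

Thus (b) is automatic except on factors $\mathrm{Sp}_2(\mathbb F_3)$. On such a factor the subspaces $X'$ are conjugate under $G_{\beta,\Lambda}$, and $\mathsf U'$ maps isomorphically onto the abelianization. So a twist of order dividing $3$ achieves (b). Finally, the groups $\mathsf U'$ generate a subgroup of index prime to $p$, which gives uniqueness.
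\hfill$\blacksquare$

From now on we write $\pi=\cInd_J^G(\kappa\otimes\tau)$ with this $\kappa$, and we define the $\pi_i$ by $\cInd_{G_{\beta,\Lambda}}^{G_\beta}\tau=\bigotimes_i\pi_i$.

\subsection{A line of lattice functions}\label{line}

Fix $i\in I$, and put $E=E_i$ and $e=e_{E/F}$. Let $X$ be an $E$-space of dimension $m$, with an $\mathfrak o_E$-lattice function $\Lambda_X$ whose set of jumps is $e^{-1}\mathbb Z$. Extend $\beta$ to a skew element on $W=X\oplus V\oplus X^\vee$ by letting it act on $X$ as $\beta_i$. Put $W_i=X\oplus V_i\oplus X^\vee$. For $t\in\mathbb Q$ consider the self-dual lattice function
$$\Lambda_t(r)=\Lambda_X(r-t)\oplus\Lambda(r)\oplus\Lambda_{X^\vee}(r+t).$$
Let $\theta_t$ be the transfer of $\theta$ to $\Lambda_t$, and let $H^1_t,J_t^1,J_t,\eta_t,L_t$ be the associated objects. By \ref{S4}, the groups $H_t^1\cap M=\tilde H^1\times H^1$ and $J^1_M=J^1_t\cap M=\tilde J^1\times J^1$ do not depend on $t$. Neither do the restriction $\tilde\theta\otimes\theta$ of $\theta_t$ and its Heisenberg representation $\eta_M=\tilde\eta\otimes\eta$. Put $U_t=H^1_t\cap U$ and $\bar U_t=H^1_t\cap\bar U$.

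Choose a defining sequence $\beta=\beta^{(0)},\beta^{(1)},\dots$ of approximations that preserve $X$, $V$ and $X^\vee$, as in \cite[Sec 5]{St08}. Let $0=r_0<r_1<\cdots$ be their levels. Normalized critical exponents do not depend on the lattice function \cite[Sec 8.1]{KSS}, so one sequence serves for all $t$. Let $B_l$ be the centralizer of $\beta^{(l)}$ and $\mathfrak a_{t,r}$ the filtration of $\mathrm{End}_F(W)$ defined by $\Lambda_t$. The orders of the stratum are then
$$\mathfrak H_t^1=\sum_lB_l\cap\mathfrak a_{t,(r_l/2)_+},\qquad\mathfrak J_t=\sum_lB_l\cap\mathfrak a_{t,r_l/2}.$$
On the block of weight $k\in\{0,\pm1,\pm2\}$ for the center of $\GL(X)$ we have $\mathfrak a_{t,r}=\mathfrak a_{0,r-kt}$. Hence $\bar U_t$ increases to $\bar U$ as $t\to-\infty$, while $U_t$ decreases. Both are locally constant outside a discrete set of \textbf{walls}. If $y^\pm$ are points just above and below a wall $y$, then
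\begin{equation}\label{wall}
U_{y^+}=J_y\cap U,\quad\bar U_{y^+}=H^1_y\cap\bar U,\qquad U_{y^-}=H^1_y\cap U,\quad\bar U_{y^-}=J_y\cap\bar U.
\end{equation}

Call the points of $(2e)^{-1}\mathbb Z$ \textbf{special}, and count them among the walls. At other points $J_t\cap U=J^1_t\cap U$, and likewise for $\bar U$. For special $y$, the function $\Lambda_y$ is a vertex. The group $\mathsf G_y=J_y/J^1_y$ has a parabolic subgroup $\mathsf P_y=\mathsf M\mathsf U_y$ with $\mathsf M=\GL_m(k_E)\times\mathsf G$, where $k_E$ is the residue field of $E$. We call the factor of $\mathsf G_y$ into which $X$ reduces the \textbf{active} factor.

Let $\NN=\tilde\NN\times G_{\beta,\Lambda}$ be the stabilizer of the line $\{\Lambda_t\}$ in $\mathcal G_\beta\cap N_{\mathcal G}(M)$. The group $\tilde\NN$ contains $E^\times\GL_m(\mathfrak o_E)$ with index $2$. It acts on the line through the infinite dihedral group generated by the reflections in the special points. Let $\NN_y$ be the stabilizer of $y$, and put $J_M=\GL_m(\mathfrak o_E)\tilde J^1\times J$.

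From now on $\WW_\pm$ are the images of the Lie algebras of $U$ and $\bar U$ in the symplectic space of $(\mathcal G,\beta)$. The function $c(w)$ refers to $\WW_+\oplus\WW_-$, and $\chi_{\mathfrak u}$ is the character $\chi(\cdot|\WW_+)$ of $M_\beta$. The image of the Lie algebra of $M$ is $\WW_X\perp\WW_V$, with one summand for each factor of $M$. For special $y$ we put $\mathsf W_y=L_{y,-}/L_{y,-}^\perp$.

\begin{lem}\label{coherent}
There is a unique extension $\bkappa$ of $\tilde\eta$ to $\tilde\NN\tilde J^1$ whose determinant on $\tilde\NN$ is $\sim$ that of the space $\omega^{L^\perp}$ for $\WW_X$. It does not depend on $V$. Put $\kappa_\NN=\bkappa\otimes\kappa$. For each special $y$ there is an extension $\kappa_y$ of $\eta_y=\eta_M\otimes S$ to $J_y$ such that:
\begin{enumerate}[(i)]
\item $\kappa_y(g)=\kappa_\NN(g)\otimes\omega(g)$ for $g\in\NN_y$, where $\omega$ is the Weil representation for $\WW_+\oplus\WW_-$;
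\item $J_y\cap U$ acts trivially on $\eta_M\otimes e_+$, and $J_y\cap\bar U$ acts trivially on $\eta_M\otimes e_-$.
\end{enumerate}
\end{lem}
\proof
The group $\tilde\NN\tilde J^1/\tilde J^1$ is an extension of the infinite dihedral group by $\GL_m(k_E)$. So it has no non-trivial character of $p$-power order, and neither do its compact subgroups containing $\GL_m(k_E)$. This gives the uniqueness of $\bkappa$, also on these subgroups, and its independence of $V$.

Let $\kappa_y$ be given by Lemma \ref{kappa}. It satisfies (ii). For $g\in\NN_y$, the operator $\kappa_y(g)(1\otimes\omega(g))^{-1}$ commutes with $1\otimes\mathrm{End}(S)$. So $\kappa_y=\kappa'\otimes\omega$ on $\NN_y$, for an extension $\kappa'=\tilde\kappa_y\otimes\kappa''$ of $\tilde\eta\otimes\eta$. Here we use that $\chi_{\mathfrak u}$ is trivial on pro-$p$ groups. The Weil representation is multiplicative and all dimensions are powers of $p$. Hence $\tilde\kappa_y$ and $\kappa''$ satisfy the determinant conditions for $\WW_X$ and $\WW_V$. In particular $\kappa''$ is the twist of $\kappa$ by a character $\alpha$ of $\mathsf G$ of $p$-power order.

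We claim that $\alpha$ is trivial on the factor of $\mathsf G$ lying in the active factor. Let $X'\subset V$ reduce into it, and let $U''\subset\mathcal G$ be the unipotent radical attached to $X\oplus X'$. Then $U'\subset U''\subset U'U$. So a vector of $\eta_M\otimes e_+$ fixed by $J^1\cap U'$ is fixed by $J^1_y\cap U''$, and hence by $J\cap U'$. Thus $\kappa''$ satisfies Lemma \ref{kappa}(b) on this factor, which proves the claim. The other factors of $\mathsf G$ are factors of $\mathsf G_y$. Twisting $\kappa_y$ on them by $\alpha^{-1}$ preserves (ii) and gives $\kappa''=\kappa$.

By uniqueness the $\tilde\kappa_y$ agree on $\GL_m(\mathfrak o_E)\tilde J^1$. The group $\tilde\NN\tilde J^1$ is the amalgam over this subgroup of the stabilizers of two adjacent special points. So two adjacent $\tilde\kappa_y$ glue to a representation $\bkappa$, which satisfies the determinant condition. By uniqueness it restricts to $\tilde\kappa_y$ for every special $y$.
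\hfill$\blacksquare$

\subsection{The lifting map}

On $\GL_E(X)\times\UU(V_i)$ the character $\chi_{\mathfrak u}$ factors through a homomorphism of algebraic groups to a torus. So it has the form $\nu'(\det a)\,\mu(\det g)$, where $\mu=1$ if $E=\Eo$. Put $\nu(z)=\nu'(z)\mu(\bar z/z)$. This is a tamely ramified character of $E^\times$, which depends on $m$ and $\Phi$. Let $\varrho$ be a depth zero supercuspidal representation of $\GL_m(E)$, induced from a representation $\btau_\varrho$ of $E^\times\GL_m(\mathfrak o_E)$. We define
\begin{equation}\label{lift}
\mathcal L_i(\varrho)=\cInd_{E^\times\GL_m(\mathfrak o_E)\tilde J^1}^{\GL_F(X)}\bigl(\bkappa\otimes\btau_\varrho\otimes(\nu\circ\det)\bigr).
\end{equation}
The inducing representation is an extended maximal simple type, with simple character $\tilde\theta$ attached to $2\beta_i$. By \cite[Ch 6]{BK}, $\mathcal L_i(\varrho)$ is supercuspidal and $\mathcal L_i$ is injective. By \ref{S3} the images for distinct $i$ are disjoint.

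\section{Reducibility}\label{red}

We keep the notation of Section \ref{line}. Let $\varrho$ be self-dual, and put $\rho=\mathcal L_i(\varrho)$ and $\sigma=\rho\otimes\pi$. Then $\sigma$ is induced from $\kappa_\NN\otimes\btau$, where $\btau=(\btau_\varrho\otimes\nu\circ\det)\otimes\tau$. Let $\mathcal V$ be the space of this type. It is a full isotypic subspace of $\sigma$ for $J_M$.

Put $\btau'=\btau\chi_{\mathfrak u}^{-1}$, and let $\sigma_0$ be the depth zero representation of $M_\beta$ that it induces. The component of $\sigma_0$ on $\GL_E(X)\times\UU(V_i)$ is
\begin{equation}\label{sigma0}
\rho'\otimes\pi'=(\varrho\otimes\pi_i)\otimes(\mu^{-1}\circ{\det}_{W_i}).
\end{equation}
The group $\NN$ normalizes $\btau'$ and $\chi_{\mathfrak u}$, hence also the type of $\sigma$. In particular $\rho$ is self-dual.

\subsection{Crossing a wall}

For $t$ not a wall, let $\mathcal I_t\subset I(s)$ be the space of functions that transform under $H_t^1$ by $\theta_t$ and are isotypic under $J_M$ for the type of $\sigma$. For $f\in\mathcal I_t$ and $w\in\NN\smallsetminus M$, the values $f(1)$ and $f(w)$ lie in $\mathcal V$. Every pair of values occurs, as one sees from functions supported on $PH^1_t\cup PwH^1_t$.

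For special $y$ choose $w_y\in\NN_y\smallsetminus M$. Each $\bar{\mathsf u}\in\bar{\mathsf U}_y\cap\mathsf P_yw_y\mathsf U_y$ lies in $\mathsf U_y\,m(\bar{\mathsf u})\,w_y\mathsf U_y$ for a unique $m(\bar{\mathsf u})\in\mathsf M$. Put
$$\mathsf B_y=\sum_{\bar{\mathsf u}\in\bar{\mathsf U}_y\cap\mathsf P_yw_y\mathsf U_y}\btau'(m(\bar{\mathsf u})).$$

\begin{lem}\label{crossing}
Let $y$ be a wall and $f\in\mathcal I_{y^+}$. The sum of $f(\bar u)$ over $\bar u\in\bar U_{y^-}/\bar U_{y^+}$ equals $f(1)$ if $y$ is not special. If $y$ is special, it equals
$$f(1)+|\mathsf W_y|^{1/2}\bigl(c(w_y)^{-1}\kappa_\NN(w_y)^{-1}\otimes\mathsf B_y\bigr)f(w_y).$$
\end{lem}
\proof
By (\ref{wall}), $f$ is fixed by $J_y\cap U$ and transforms under $H^1_y$ by $\theta_y$. Suppose that $y$ is not special. For $\bar u\in J^1_y\cap\bar U$ and $u\in J^1_y\cap U$ we have
$$f(\bar u)=f(u\bar u)=\theta_y(\bar u^{-1}u\bar uu^{-1})f(\bar u).$$
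By \ref{S1} this forces $f(\bar u)=0$ unless $\bar u\in H^1_y$.

Now let $y$ be special. Let $\mathcal K$ be the space of $\kappa_y$, and $p_\pm$ the orthogonal projections onto $\eta_M\otimes e_\pm$. Put $Q=J_M(J_y\cap U)$. By Lemma \ref{coherent} and (\ref{levi}), $Q$ acts on $p_+\mathcal K$ through the representation $\kappa_\NN\chi_{\mathfrak u}$ of $J_M$. So the $(\tilde\theta\otimes\theta)$-eigenspace of $\sigma$ is $p_+\mathcal K\otimes\mathcal T$, where $\mathcal T$ is a finite dimensional representation of $\mathsf M$ containing $\btau'$.

Since $J_y$ normalizes $\theta_y$, the restriction of $f$ to $J_y$ takes its values in this eigenspace. It therefore lies in $\Ind_{QH^1_y}^{J_y}(p_+\mathcal K\otimes\mathcal T)$, with $H^1_y$ acting by $\theta_y$. Consider the $J_y$-map
$$\mathcal K\otimes\Ind_{\mathsf P_y}^{\mathsf G_y}\mathcal T\longrightarrow\Ind_{QH^1_y}^{J_y}(p_+\mathcal K\otimes\mathcal T),\qquad v\otimes\phi\longmapsto\bigl(g\mapsto p_+\kappa_y(g)v\otimes\phi(g)\bigr).$$
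It is injective because $J^1_y$ acts irreducibly on $\mathcal K$. It is bijective because $[J_y:QH^1_y]=[\mathsf G_y:\mathsf P_y]\,|\mathsf W_y|$. So $f|_{J_y}$ is the image of a sum $\sum_kv_k\otimes\phi_k$.

Invariance under $J_y\cap U$ and Lemma \ref{coherent}(ii) allow us to take $v_k\in p_+\mathcal K$ and $\phi_k$ fixed by $\mathsf U_y$. The $\phi_k$ may also be taken isotypic for the cuspidal representation $\btau'$ of $\mathsf M$. By Mackey's formula they are then supported on $\mathsf P_y\cup\mathsf P_yw_y\mathsf U_y$. Hence
$$\sum_{\bar{\mathsf u}\in\bar{\mathsf U}_y}\phi_k(\bar{\mathsf u})=\phi_k(1)+\mathsf B_y\phi_k(w_y).$$

The sum of $\kappa_y(\bar u)$ over the cosets of $H^1_y\cap\bar U$ in any fiber of $J_y\cap\bar U\to\bar{\mathsf U}_y$ is $|\mathsf W_y|p_-$, again by Lemma \ref{coherent}(ii). Also $|\mathsf W_y|\,p_+p_-p_+=p_+$. So the sum in the statement is
$$\sum_kv_k\otimes\bigl(\phi_k(1)+\mathsf B_y\phi_k(w_y)\bigr).$$
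Finally $f(1)=\sum_kv_k\otimes\phi_k(1)$, and Lemmas \ref{weil}(ii) and \ref{coherent}(i) give
$$f(w_y)=|\mathsf W_y|^{-1/2}c(w_y)\sum_k\kappa_\NN(w_y)v_k\otimes\phi_k(w_y).$$
This proves the lemma.
\hfill$\blacksquare$

\subsection{Reduction to depth zero}

Fix $w\in\NN\smallsetminus M$ and write $w_y=m_yw$. Choose a Haar measure on $\bar U_\beta=\bar U\cap\mathcal G_\beta$. Through the exponential map, give $\bar U$ the product of this measure and $d_w$. Let $\delta_P$ and $\delta_\beta$ be the modular characters of $P$ and $P\cap\mathcal G_\beta$, and put
\begin{equation}\label{C0}
C_t^0(s)=\sum_{y<t\text{ special}}\vol(\bar U_{y^+}\cap\mathcal G_\beta)\,\delta_\beta(m_y)^{1/2}\,|\det m_y|^s\,\mathsf B_y\,\btau'(m_y),
\end{equation}
where $\det m_y$ is the determinant on $X$.

\begin{prop}\label{reduction}
For $f\in\mathcal I_t$ we have
$$\ell_s(f)=\vol(\bar U_t)f(1)+C_t(s)f(w),\qquad C_t(s)=c(w)^{-1}\kappa_\NN(w)^{-1}\otimes C_t^0(s).$$
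For $(\mathcal G_\beta,\sigma_0)$ the same formula holds with $C^0_t(s)$ in place of $C_t(s)$.
\end{prop}
\proof
For $t'<t$ not a wall, let $f_{t'}$ be the average of $f$ under $\bar U_{t'}$. The function $f$ is fixed by $U_{t'}$, so the Iwahori decomposition shows that $f_{t'}$ is its projection to the $\theta_{t'}$-eigenspace. Thus $f_{t'}\in\mathcal I_{t'}$. Since $w_y\bar Uw_y^{-1}=U$, we have
$$f_{t'}(w_y)=f(w_y)=\delta_P(m_y)^{1/2}\sigma_s(m_y)f(w).$$
Also $\int_{\bar U_{t'}}f=\vol(\bar U_{t'})f_{t'}(1)$. Apply Lemma \ref{crossing} to $f_{y^+}$ at each wall $y<t$. For $\Re(s)\gg0$ this gives the stated formula, with
$$C_t(s)=\sum_{y<t\text{ special}}\vol(\bar U_{y^+})\,|\mathsf W_y|^{1/2}\bigl(c(w_y)^{-1}\kappa_\NN(w_y)^{-1}\otimes\mathsf B_y\bigr)\delta_P(m_y)^{1/2}\sigma_s(m_y).$$

By \ref{S1}, $\vol(\bar U_{y^+})$ is the product of $\vol(\bar U_{y^+}\cap\mathcal G_\beta)$ and the $d_w$-volume of $L^\perp_{y,-}$. Parts (i) and (ii) of Lemma \ref{weil} give
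$$c(w_y)|\mathsf W_y|^{-1/2}=\chi_{\mathfrak u}(m_y)\,(\delta_P/\delta_\beta)(m_y)^{1/2}\,c(w)\vol_{d_w}(L^\perp_{y,-}).$$
On $\mathcal V$ we have $\sigma(m_y)=\kappa_\NN(m_y)\otimes\btau(m_y)$, and $\kappa_\NN(w_y)^{-1}\kappa_\NN(m_y)=\kappa_\NN(w)^{-1}$. Substituting, each term becomes $c(w)^{-1}\kappa_\NN(w)^{-1}$ tensored with the corresponding term of (\ref{C0}). The statement for $\mathcal G_\beta$ is the same calculation with trivial $\theta$ and $\WW=0$.
\hfill$\blacksquare$

\begin{prop}\label{jfunction}
We have $j(s,\sigma)\doteq j(s,\sigma_0)$.
\end{prop}
\proof
Take $w=w_y$ for a special $y$, and transport $d_w$ to $\WW_+$ by $w$. Proposition \ref{reduction} also holds with $P$ and $\bar P$ exchanged. By Lemma \ref{weil}(ii) the constant $c(w)$ is the same. Denote the resulting operators by $\bar C_t(s)$.

Let $f\in\mathcal I_{y^+}$ have $f(1)=v$ and $f(w)=0$, and put $f'=J_{\bar P|P}f$. Then $f'(1)=\vol(\bar U_{y^+})v$. The translate $w\cdot f$ lies in $\mathcal I_{y^-}$, so $f'(w)=C_{y^-}(s)\sigma(w^2)v$. Applying the formula for $\bar P$ to $f'$, we get
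$$j(s,\sigma)v=\vol(U_{y^+})\vol(\bar U_{y^+})\,v+\bar C_{y^+}(s)\,C_{y^-}(s)\,\sigma(w^2)v.$$
The same identity holds for $\sigma_0$, and we compare the two. The first terms agree, because $L_{y,+}$ and $L^\perp_{y,-}$ have volumes $|\mathsf W_y|^{1/2}$ and $|\mathsf W_y|^{-1/2}$. The second terms agree, because $c(w)^2=\chi_{\mathfrak u}(w^2)$ gives $\sigma(w^2)=c(w)^2\kappa_\NN(w)^2\otimes\btau'(w^2)$ on $\mathcal V$.
\hfill$\blacksquare$

\subsection{Jordan blocks}

We can now prove Theorem \ref{main}(i). By \ref{L4}, every $\varrho$ occurring in $\Jord(\pi_i)$ has depth zero. By (\ref{sigma0}), $j(s,\sigma_0)$ is the function $j(s,\varrho\otimes\pi_i)$ of the group $\UU(W_i)$. So Proposition \ref{jfunction}, \ref{L3} and \ref{L2} show that $(\mathcal L_i(\varrho),a)\in\Jord(\pi)$ whenever $(\varrho,a)\in\Jord(\pi_i)$. These blocks are distinct. Their total dimension is $\sum_i[E_i:F]\dim\varphi_{\pi_i}=\hat N$, so there are no others. \hfill$\blacksquare$

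In particular, a supercuspidal representation whose parameter has depth zero has depth zero itself.

Suppose now that $(\varrho,1)\in\Jord(\pi_i)$, so that $(\rho,1)\in\Jord(\pi)$. Taking residues in Proposition \ref{reduction}, we obtain for $w\in\tilde\NN\smallsetminus M$ the identity
\begin{equation}\label{key}
\mathsf r_\pi(w)\doteq c(w)^{-1}\,\bkappa(w)^{-1}\otimes\mathsf r_{\pi'}(w)\qquad\text{on }\mathcal V.
\end{equation}

\section{Main calculations}\label{calc}

By \ref{L2}, it is enough to prove Theorem \ref{main}(ii) for $a=1$. So we assume that $(\varrho,1)\in\Jord(\pi_i)$ and evaluate (\ref{key}). Put $r=N-n_i$.

\subsection{A quadratic form}

We have $\WW_+=\WW_1\oplus\WW_2$, where $\WW_k$ has weight $k$ for the center of $\GL(X)$. Accordingly $c=c_1c_2$ and $\chi_{\mathfrak u}=\chi_1\chi_2$. The space $\WW_2$, and so $c_2$ and $\chi_2$, do not depend on $V$.

The weight $1$ part of the Lie algebra consists of the elements $x=A-A^*$ with $A\in\Hom_F(V,X)$. Identify $\Hom_F(V,X)$ with $X\otimes_F\bar V$, by letting $\mathsf x\otimes v$ be the map $v'\mapsto h(v',v)\mathsf x$. Then $T=\beta\otimes1+1\otimes\beta$. For $w=w_b$ we have
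$$\langle x,wx'\rangle=\tr\bigl([\beta,x]\,wx'w^{-1}\bigr)=-\tr\bigl((TA)A'^*w^{-1}\bigr)-\tr\bigl((TA)^*wA'\bigr).$$
The last two terms are conjugate. For $A=\mathsf x\otimes v$ and $A'=\mathsf x'\otimes v'$ one finds $\tr(A^*wA')=\overline{b(\mathsf x,\mathsf x')}\,h(v,v')$. Hence, with $\mathrm{Re}\,z=(z+\bar z)/2$,
\begin{equation}\label{form}
\tfrac12\langle x,w_bx'\rangle=-\mathrm{Re}\,(b\otimes\bar h)(Tx,x').
\end{equation}

Now $X\otimes_F\bar V=X\otimes_E(E\otimes_F\bar V)$, and $T$ acts on the second factor, with kernel $\Hom_E(V_i,E)$. Let $D$ be the orthogonal complement of this kernel. Then
\begin{equation}\label{D}
\WW_1=X\otimes_ED,\qquad\dim_ED=r,\qquad\det(T|D)=\Delta_i'.
\end{equation}
On $\GL_E(X)$ we have $\chi_1=\chi_D\circ\det$, where $\chi_D(z)=\chi(z|D)$.

\subsection{The null block of symplectic and orthogonal groups}\label{null}

Assume that $F=\Fo$ and $i=o$. Then $\WW_2=0$, the representation $\bkappa$ is trivial, and $D$ is the space $V'=V_o^\perp$, of even dimension $r$. The character $\chi_D$ is the restriction to $F^\times$ of $\prod_{j\ne o}\sgn_{E_j}^{n_j}$, that is,
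$$\chi_D(z)=(z,(-1)^{r/2}\Delta_o).$$
We have $\pi'=\pi_o$ and $\rho=\varrho\otimes\chi_D$. So $R\circ\rho=R\circ\varrho$ and $\mathcal A_\rho=\mathcal A_\varrho$.

Put $w=w_{tb_0}$. With respect to $h_o=\Delta_oh$, this element belongs to the form $\Delta_otb_0$. Comparing (\ref{LIR2}) for $\pi$ and $\pi_o$ by means of (\ref{key}), we get
\begin{equation}\label{ratio}
\frac{\xi_\pi(\rho,1)}{\xi_{\pi_o}(\varrho,1)}=\frac{k(V,\rho)}{k(V_o,\varrho)}\;\omega_\varrho(\Delta_o)\,c(w)^{-1}.
\end{equation}

\subsubsection{Orthogonal groups}

Suppose first that $m$ is even, as it must be when $N$ is odd. Then $b_0$ is alternating, $w^2=-1$ on $\WW_+$, and the quadratic form (\ref{form}) is a tensor product of two alternating forms. It is therefore split, and $c(w)=1$ by Lemma \ref{weil}(iii). For $N$ odd we have $\omega_\varrho=1$. For $N$ even we have $\omega_\rho=\omega_\varrho$ and $\det h\equiv\Delta_o\det h_o$ modulo squares. In both cases (\ref{ratio}) equals $1$.

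If $m$ is odd, then $N$ is even. Also $m=1$, since $\varrho$ is self-dual of depth zero. Then $t=-2$, and (\ref{ratio}) equals $e(V)e(V_o)\chi_D(\det h)c(w)^{-1}$. Let $g$ act by $T^{-1}$ on $\WW_+$ and by $-T$ on $\WW_-$. It is symplectic and $(wg)^2=-1$. By Lemma \ref{weil} and (\ref{form}), $c(wg)=c(w)\chi(T|\WW_+)^{-1}$ and $c(wg)^{-1}=\gamma(-2h|_{V'})$. So (\ref{ratio}) equals
\begin{equation}\label{uo}
u_o=e(V)\,e(V_o)\,\chi_D(-2\det h)\,\gamma(h|_{V'})\prod_{j\ne o}\chi_{f_j}(\beta_j)^{-n_j},
\end{equation}
where $f_j$ is the minimal polynomial of $\beta_j$. This sign does not depend on $\varrho$, as the theorem asserts.

\subsubsection{Symplectic groups}

Let $q(v)=h(\beta v,v)$, a quadratic form on $V'$ with discriminant character $\chi_D$. For symmetric $b$, Lemma \ref{weil}(iii) and (\ref{form}) give
$$c(w_b)^{-1}=\gamma(-b\otimes q)=\gamma(q)^m\chi_D(\det(-b)).$$
By Lemma \ref{weil}(i) the outer equality holds for all $b$. With $b=(-1)^mb_0$ we get $c(w)^{-1}=\gamma(q)^m$.

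By (\ref{deligne}), $\varepsilon(\rho)=\varepsilon(\varrho)\varepsilon(\chi_D)^m\omega_\varrho((-1)^{r/2}\Delta_o)$. The values of $\omega_\varrho$ in (\ref{ratio}) now cancel, and (\ref{ratio}) equals $u^m$, where
$$u=\varepsilon(\chi_D)\,\chi_D(-1)^{N/2}\,\gamma(q).$$

It remains to find $\gamma(q)$. We have $q=\perp_{j\ne o}\tr_{E_j/F}(\beta_j\Delta_j^{-1}h_j)$. If $n_o=0$ and all $e(V_j)=1$, then $q$ contains $\KK_{r-1}$ by Lemma \ref{kostant}. It is then the sum of hyperbolic planes and a plane representing $(-1)^{r/2-1}$, so $\gamma(q)=\varepsilon(\chi_D)\chi_D(-1)^{r/2-1}$. In general $\Delta_j$ acquires the factor $\beta_j^{n_o}$, and (\ref{herm}) gives
$$\gamma(q)=\varepsilon(\chi_D)\,\chi_D(-1)^{r/2-1+n_o/2}\prod_{j\ne o}e(V_j).$$
Since $\varepsilon(\chi_D)^2=\chi_D(-1)$, we obtain $u=\prod_{j\ne o}e(V_j)$, as required.

\subsection{Unitary blocks}

In all remaining cases $E\ne\Eo$. Put $\Delta=\Delta_i$, $\lambda=\lambda_E$ and $\sgn=\sgn_E$, and fix $\zeta\in E^\times$ with $\bar\zeta=-\zeta$. Thus $\sgn(\zeta^2)=\sgn(-1)=\lambda^2$. On $W_i$ write $h=\tr_{E/F}h_E$, so that $h_i=\Delta h_E$. We now index the elements $w_b$ by $E$-forms $b$, using $h_E$.

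Identify $X$ with the space $\KK_m$ over $E$, with form $b_0$, so that its standard basis spans a lattice of $\Lambda_X$. Let $z_0\in\{1,\zeta\}$ be such that $b=z_0b_0$ is $(-\epsilon_h)$-Hermitian, and put $w=w_b$. Then $w\in\tilde\NN$, and $w^2=-1$ on $\WW_1$.

Call a quantity \textbf{constant} if it depends only on $(X,\beta_i,\tilde\theta,\rho)$, on the type of $G$ and on the parity of $N$. For example $c_2(w)$ and $\bkappa(w)$ are constant.

\begin{prop}\label{constant}
The quotient $\xi_\pi(\rho,1)/\xi_{\pi_i}(\varrho,1)$ is constant.
\end{prop}
\proof
\emph{Step 1: the Weil index.} By (\ref{form}) and Lemma \ref{weil}(iii), $c_1(w)^{-1}$ is the Weil index of the Hermitian form $-b\otimes\bar h(T\cdot,\cdot)$ on $X\otimes_ED$. The form $\bar h$ has determinant $\det h$ on $E\otimes_F\bar V$. On $\ker T$ it is the conjugate of $h_E$, which has determinant $\bar\Delta^{-n_i}\det h_i$. By (\ref{herm}) and (\ref{D}),
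\begin{equation}\label{c1}
c_1(w)^{-1}=\lambda^{mr}\,e(V_i)^m\sgn(Y^m),\qquad Y=(-z_0)^r\,\Delta_i'\,\bar\Delta^{n_i}\det h.
\end{equation}
Take $m=1$ in this calculation and scale $b$ by an element of $\Eo^\times$. Lemma \ref{weil}(i) then shows that
\begin{equation}\label{chiD}
\chi_D|_{\Eo^\times}=\sgn^r.
\end{equation}

\emph{Step 2: the depth zero residue.} The representation $\rho^\flat=\rho'\otimes\chi_D$ is constant, since it is obtained from the depth zero part of $\rho$ by twisting by $\chi_2^{-1}$. By (\ref{chiD}), $\mathrm{As}^{(-1)^{n_i}}\rho'\cong\mathrm{As}^{(-1)^N}\rho^\flat$. So the root number of this representation is constant, and so is $\mathcal A_{\rho'}$.

With respect to $h_i$, the element $w$ belongs to the form $\Delta z_0b_0$. Apply Proposition \ref{residue} to $\pi'$, and use \ref{L1} and (\ref{sigma0}). Up to a constant operator and a positive factor, $\mathsf r_{\pi'}(w)$ is
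$$\xi_{\pi_i}(\varrho,1)\,e(V_i)^m\,\lambda^{m[n_i]}\,\omega_{\rho'}(z),\qquad z=(-1)^m\Delta z_0\zeta^{-n_i}.$$
The factor $e(V_i)^m$ cancels against the one in (\ref{c1}). By (\ref{key}), $\mathsf r_\pi(w)$ is therefore $\xi_{\pi_i}(\varrho,1)Z$ up to a constant operator and a positive factor, where
$$Z=\lambda^{mr+m[n_i]}\sgn(Y^m)\,\omega_{\rho'}(z).$$
On the other hand, by (\ref{LIR2}), it is $\xi_\pi(\rho,1)k(V,\rho)^{-1}$ in the same sense. We must show that $Z\,k(V,\rho)$ is constant.

\emph{Step 3: central characters.} Since $\rho'$ has parity $(-1)^{n_i-1}$, we have $\omega_{\rho'}|_{\Eo^\times}=\sgn^{m(n_i-1)}$. Let $\varsigma$ be the restriction of $\sgn$ to $\Fo^\times$. An element $a\in\Fo^\times$ of the center of $\GL(X)$ acts trivially on $\WW_X$, so the scalar $\bkappa(a)$ has $p$-power order. As $w$ inverts $a$, this scalar is $1$. The element $a$ acts on $\WW_2$ by $a^2$, so $\chi_2(a)=1$. With (\ref{chiD}) we get
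\begin{equation}\label{central}
\omega_\rho|_{\Fo^\times}=\varsigma^{m(N-1)}.
\end{equation}

\emph{Step 4: $m$ even.} We have $\bar\Delta=\epsilon_h(-1)^{n_i-1}\Delta$ and $\bar z_0=\epsilon_hz_0$. As $\epsilon_h^N=1$, this gives $\bar Y=(-1)^rY$ and $\bar z=-z$. Hence $\sgn(Y^m)=\sgn(-1)^{rm/2}$, and by (\ref{chiD})
$$\omega_{\rho'}(z)=\omega_{\rho'}(\zeta)=\omega_{\rho^\flat}(\zeta)\sgn(-1)^{rm/2}.$$
So $Z=\lambda^{mN}\omega_{\rho^\flat}(\zeta)$, which is constant because $\lambda^{2m}=1$. By (\ref{central}) and the table, $k(V,\rho)$ is constant too, since $n=m[E:F]$ is even.

\emph{Step 5: $m$ odd.} Now $\bar z_0=-\epsilon_hz_0$, and both $Y$ and $z$ lie in $\Eo$. Since $\binom{n_i}2\equiv\lfloor n_i/2\rfloor\bmod2$, we have
$$\lambda^{m[n_i]}\omega_{\rho'}(z)=\lambda^{m[n_i]}\sgn(z^{n_i-1})=\lambda^{mn_i}\sgn\bigl((-\Delta z_0)^{n_i-1}\bigr).$$
Removing the norm $(\Delta\bar\Delta)^{n_i-1}$, we get
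$$Z=\lambda^{mN}\sgn\bigl((-z_0)^{N-1}\,\Delta_i'\bar\Delta\,\det h\bigr).$$
By (\ref{Delta}), $\Delta_i'\bar\Delta$ is a norm, multiplied by $\beta_i$ in the even orthogonal case. This is the reason for the choice of $\Delta$. Replacing $N$ by $N+2$ multiplies the part of $Z$ not involving $\det h$ by $\lambda^2\sgn(z_0^2)$. This number is $\varsigma(-1)$ if $\epsilon_h=-1$, and $1$ if $\epsilon_h=1$. So, up to a constant,
\begin{equation}\label{Z}
Z=\begin{cases}\varsigma(\det h)\,\varsigma(-1)^{N/2}&\text{if }\epsilon_h=-1,\\ \varsigma(\det h)&\text{if }\epsilon_h=1.\end{cases}
\end{equation}

We check that $k(V,\rho)$ has the same form, using (\ref{central}).
\begin{itemize}
\item For $G$ unitary, $\varsigma=\sgn_F^{[E:F]}$, so $e(V)^n=\varsigma(\det h)$. Replacing $N$ by $N+2$ multiplies the rest of $k(V,\rho)$ by $\varsigma(-1)^{N-1}$.
\item For $G$ symplectic, $\det h=1$ and $\omega_\rho(-1)=\varsigma(-1)$.
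\item For $G$ odd orthogonal, $\det h=1$ and $k(V,\rho)=1$.
\item For $G$ even orthogonal, $n$ is even and $\omega_\rho=\varsigma$.
\end{itemize}
In each case $k(V,\rho)$ is a constant times the sign (\ref{Z}). So $Z\,k(V,\rho)$ is constant.
\hfill$\blacksquare$

\subsection{The value of the constant}

To finish the proof of Theorem \ref{main}(ii), we show that the constant in Proposition \ref{constant} is $1$. We may replace $(V,\pi)$ by any pair with the same type and the same parity of $N$ that gives rise to $(X,\beta_i,\tilde\theta,\rho)$.

First let $G$ be unitary and $i=o$, so that $\rho$ has depth zero and parity $(-1)^{N-1}$. If $m\equiv N\bmod2$, take the parameter $\rho$. Otherwise take the sum of $\rho$ and a different tamely ramified self-dual character of the same parity. A member $\pi$ of this packet is supercuspidal by \ref{L2}, and has depth zero by Theorem \ref{main}(i). For it we have $\beta=0$ and $\pi_o=\pi$, and $\mathcal L_o$ is the identity. So the constant is $1$.

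Now let $i\ne o$. Take $I=\{i,o\}$ and $n_i=m$, and choose $n_o\in\{0,1\}$ so that the total dimension has the parity of $N$. Take $(V_i,h_i)=\KK_m$ and $(V_o,h_o)=\KK_{n_o}$, and define $h$ by (\ref{hi}). By Lemma \ref{kostant}, the new space $V$ is normalized and $e(V)=1$.

Let $\varrho$ be the representation with $\mathcal L_i(\varrho)=\rho$ for the new space. It has the parity of $\rho^\flat\otimes\chi_D^{-1}$. The constant representation $\rho^\flat$ has parity $(-1)^{N-1}$, so $\varrho$ has parity $(-1)^{m-1}$ by (\ref{chiD}). Thus $\varrho$ is the parameter of a representation $\pi_i$ of $\UU(V_i)$. As before, $\pi_i$ is supercuspidal of depth zero. Let $\pi_o$ be trivial, and let $\pi$ be built from $\pi_i\otimes\pi_o$ and the transfer of $\theta$.

By Theorem \ref{main}(i), $\Jord(\pi)$ consists of $(\rho,1)$ and at most one other block. The other block comes from the index $o$, and it occurs only if $G$ is symplectic, or unitary with $n_o=1$. We have proved the theorem for such blocks, so its label is $e(V_i)=1$ in the first case and $e(V_o)=1$ in the second. By \ref{L1},
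$$\xi_\pi(\rho,1)=e(V)=1\qquad\text{and}\qquad\xi_{\pi_i}(\varrho,1)=e(V_i)=1.$$
So the constant is $1$, and Theorem \ref{main} is proved. \hfill$\blacksquare$

\section{Examples}

\subsection{Depth zero representations}

Let $\beta=0$, so that $E=F$ and $\btau'=\btau$. The special points are the half-integers.

\begin{prop}\label{depthzero}
Let $\pi$ have depth zero and $(\rho,1)\in\Jord(\pi)$. Choose the basis of $X$ so that $w=w_{tb_0}$ lies in $\NN$. Then on the inducing type we have
$$\xi_\pi(\rho,1)\doteq k(V,\rho)\,\varepsilon(R\circ\rho)\,\mathcal A_\rho\sum_{y\in\{0,1/2\}}|\mathsf U_y|^{-1/2}\,\mathsf B_y\,\btau(w_yw^{-1}).$$
\end{prop}
\proof
We sum the series (\ref{C0}). Let $t$ be a point of an interval between adjacent special points, and $y$ either endpoint. The square of $\vol(\bar U_{y^+})|\mathsf U_y|^{1/2}\delta_P(m_y)^{1/2}$ is
$$\vol(\bar U_t)\vol(w_yU_tw_y^{-1})\,\delta_P(m_y)=\vol(\bar U_t)\vol(wU_tw^{-1}).$$
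So this quantity is the same for all special $y$. Conjugation by a uniformizer in the center of $\GL(X)$ moves $y$ by $1$. It fixes $\mathsf B_y$ and multiplies $m_y$ by a norm, on which $\btau$ is trivial. The series is thus a sum of two geometric series with ratio $|\varpi_F|^{2ms}$. Its residue at $0$ is a positive multiple of the sum in the statement, and we conclude by (\ref{LIR2}).
\hfill$\blacksquare$

The operators $\mathsf B_y$ are the analogues of the coefficients $b_y$ and $b_z$ of \cite[Sec 6.2]{Tam}. The root numbers that occur here are tame. We do not evaluate the sums in terms of Lusztig's classification.

\subsection{Epipelagic representations}

We prove Corollary \ref{epi}. When $n_i=1$, the group $\UU(V_i)$ is a torus and $\pi_i$ is a character. So $\Jord(\pi_i)$ has one element, whose label is $e(V_i)$ by \ref{L1}. By (\ref{hi}), $\det h_i=c_i\Delta_i$, and $\Delta_i'=\Phi'(\beta_i)$. The formula now follows from Theorem \ref{main}. For the epipelagic strata of \cite[Sec 5]{Tam} we have $n_i=1$ for all $i\ne o$. \hfill$\blacksquare$

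The members of an epipelagic packet in \cite[Sec 9]{Tam} arise from different embeddings of $F[\beta]$, that is, from different classes of the $c_i$ modulo norms. The corollary attaches to each of them its character of the component group.

\begin{rmk}
Take $G=\mathrm{SL}_2(F)$ and $E=F[\beta]$ quadratic. The packet has two members, with parameter $\rho\oplus\sgn_E$, and both labels equal $\sgn_E(2c\beta)$. They are trivial exactly when $h(\beta v,v)=1$ for some $v$, that is, when $\beta$ is conjugate to a companion matrix in the basis of $\KK_2$. This agrees with the genericity criterion of \cite{DR}. More generally, the value of $u_o$ for symplectic groups was computed in Section \ref{null} without using \ref{L1}, and it is exactly the value that makes the labels in Theorem \ref{main} multiply to $1$.
\end{rmk}

\end{document}
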